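\documentclass[a4paper,oneside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\B}{\mathsf B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calR}{\mathcal R}
\newcommand{\calV}{\mathcal V}
\newcommand{\calY}{\mathcal Y}
\newcommand{\mm}{\mathfrak m}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\mathrm{dist}}
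\newcommand{\var}{\mathrm{Var}}

\title{Critical phase of $d$-dimensional Voronoi percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Voronoi percolation on $\bbR^d$ at and near its critical point, in every dimension. We obtain the following results, which are new for all $d\ge3$.
\begin{itemize}
\item At criticality, the probability that the origin is connected to distance $n$ is at most a negative power of $n$. In particular there is no unbounded cluster, and the phase transition is continuous.
\item Above criticality, the percolation probability is at most a power of $p-p_c$, and percolation occurs in a slab whose thickness is polynomial in $1/(p-p_c)$.
\end{itemize}
The proof does not use the Kozma--Nitzan inequality, on which the recent proofs of continuity for Bernoulli percolation rest. It combines a concentration inequality for the algorithm that explores a cluster with an induction on scales.
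\end{abstract}

\section{Introduction}

\paragraph{Definition of the model} Fix $d\ge2$. Write $\B(x,s)$ for the closed Euclidean ball of radius $s$ centered at $x$. Let $\eta$ be a Poisson point process of intensity $1$ on $\bbR^d$, whose points are called \emph{nuclei}. Each nucleus is independently black with probability $p$ and white otherwise, and $\bbP_p$ denotes the resulting law. A point of $\bbR^d$ is \emph{black} if one of its nearest nuclei is black. We write $A\lr A'$ if a continuous black path joins $A$ to $A'$. For real $n>0$, set
\[
\theta_n(p):=\bbP_p[0\lr\partial\B(0,n)],\qquad \theta(p):=\lim_{n\to\infty}\theta_n(p),\qquad p_c:=\inf\{p:\theta(p)>0\}.
\]
It is classical that $0<p_c<1$; see \cite{BBQ,DRT19}.

\paragraph{Main result} Duminil-Copin, Raoufi and Tassion used randomized algorithms to prove sharpness of the phase transition for two continuum models, Poisson-Boolean percolation \cite{DRT20} and Voronoi percolation \cite{DRT19}. Both proofs go through a differential inequality. In the Voronoi case it states that for integers $n\ge1$, uniformly for $p$ in a compact subset of $(0,1)$,
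\begin{equation}\label{eq:DRT}
\theta_n'(p)\ge c\,\frac{n}{\Sigma_n(p)}\,\theta_n(p),\qquad\text{where }\Sigma_n(p):=1+\sum_{k=1}^{n-1}\theta_k(p).
\end{equation}
This yields exponential decay of $\theta_n(p)$ for $p<p_c$, and $\theta(p)\ge c(p-p_c)$ for $p>p_c$. It gives no upper bound at $p_c$ itself. Our main result provides one.

\begin{theorem}[Polynomial decay at criticality]\label{thm:main}
For every $d\ge2$, there exist $\zeta>0$ and $C<\infty$ such that
\[
\theta_n(p_c)\le Cn^{-\zeta}\qquad\text{for every }n\ge1.
\]
In particular, $\theta(p_c)=0$.
\end{theorem}

In the plane, $p_c=1/2$ \cite{BR06}, the absence of percolation at $1/2$ is due to Zvavitch \cite{Zva}, and polynomial decay is due to Tassion \cite{Tas}. These arguments use duality. For $d\ge3$, the two non-critical phases are described in \cite{DRT19} and \cite{DS}. We know of no earlier proof that $\theta(p_c)=0$ in any dimension $d\ge3$.

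For Bernoulli percolation on $\bbZ^d$, the equality $\theta(p_c)=0$ was established in 2026. Kozma and Nitzan \cite{KN} had reduced it to the gluing inequality
\begin{equation}\label{eq:KN}
\bbP[o\lr t]\ge\bbP[o\lr A]\,\min_{a\in A}\bbP[a\lr t].
\end{equation}
Proofs of this inequality and of its variants are given in \cite{Led,OAI,Bla,Gou}, and an application to long-range models in \cite{Pei}. Theorem~\ref{thm:main} does not follow from these works. Inequality \eqref{eq:KN} concerns independent edges. It can be applied conditionally on the Voronoi tessellation, but the minimum then picks out the worst place in a random environment. Moreover, the resulting proofs give no power law. For Bernoulli percolation in intermediate dimensions, a polynomial bound is recorded as open in \cite[Section 10.1]{Ising}.

\paragraph{Behavior near $p_c$} The proof also controls the model on both sides of the critical point.

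\begin{corollary}\label{cor:near}
For every $d\ge2$, there exist $c,C>0$ such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)},noitemsep]
\item For $p\ge p_c$, we have $\theta(p)\le C(p-p_c)^c$.
\item For $p\in[p_c/2,p_c]$ and integers $n\ge1$, we have $\theta_n(p)\le\exp(-c(p_c-p)n^c)$.
\item For $p>p_c$ and $N=C(p-p_c)^{-C}$, the black part of the slab $\bbR^2\times[-N,N]^{d-2}$ has an unbounded component with positive probability.
\end{enumerate}
\end{corollary}

The third item is a quantitative form of the Grimmett--Marstrand theorem \cite{GM}. Its qualitative version for Voronoi percolation is due to Dembin and Severo \cite{DS}.

\paragraph{Strategy of the proof of Theorem~\ref{thm:main}} Call a scale $n$ \emph{$\zeta$-regular} at $p$ if
\begin{equation}\label{eq:reg}
\theta_n(p)\ge n^{-\zeta}\qquad\text{and}\qquad\theta_s(p)\le(n/s)^\zeta\,\theta_n(p)\quad\text{for every }s\in(0,n].
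\end{equation}
Everything follows from a finite-size criterion.

\begin{proposition}\label{prop:main}
Fix $d\ge2$ and $p_0\in(0,\frac12)$. There exist $\zeta\in(0,1)$ and $n_0\ge1$ with the following property. Suppose that $p\in[p_0,1-p_0]$ and that $n\ge n_0$ is $\zeta$-regular at $p$. Then for every $p'$ close enough to $p$, the black part of $\bbR^2\times[-n,n]^{d-2}$ has an unbounded component with positive $\bbP_{p'}$-probability.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:near}]
Choose $p_0$ so that $[p_0,1-p_0]$ contains $p_c/2$ and $(1+p_c)/2$. Suppose that $N^\zeta\theta_N(p)>n_0^\zeta$ for some $N$. The function $s\mapsto s^\zeta\theta_s(p)$ is upper semicontinuous and vanishes at $0$, so it attains its maximum over $(0,N]$. Any maximizer is larger than $n_0$ and is $\zeta$-regular.

At $p=p_c$, the proposition would then give percolation for some $p'<p_c$, which is impossible. Hence $\theta_N(p_c)\le(n_0/N)^\zeta$ for all $N$, which is the theorem.

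For $p_c<p\le(1+p_c)/2$, the same observation applies with $N=n_0(2/\theta(p))^{1/\zeta}$. Since $\theta(p)\ge c(p-p_c)$, this gives (iii); larger $p$ follow by monotonicity. Item (ii) follows by integrating \eqref{eq:DRT} from $p$ to $p_c$, since $\Sigma_n(p)\le\Sigma_n(p_c)\le Cn^{1-\zeta}$. For (i), note that outside an event of probability $Ce^{-cn^d}$, only the nuclei in $\B(0,2n)$ matter for $\theta_n$. Thus
\[
\theta(p)\le\theta_n(p_c)+C(p-p_c)n^d+Ce^{-cn^d},
\]
and we take $n=(p-p_c)^{-1/(d+\zeta)}$.
\end{proof}

The proof of Proposition~\ref{prop:main} has three parts.

First, we explore the cluster of a set $S$ and follow the conditional probability that $S$ is connected to a target $T$. The exploration only examines locations at which a black nucleus would be connected to $S$. If the state of such a location matters for the cluster of $T$, then it is pivotal for $S\lr T$. So all martingales describing the cluster of $T$ have increments bounded by the same pivotal probabilities. This gives a substitute for \eqref{eq:KN} which loses a factor $\log\#A$.

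Second, we remove the logarithm. We show that if $S$ may reach a ball in which the cluster of $T$ has a substantial density, then the exploration must contribute a definite amount to the variance of $\one_{S\lr T}$. We prove this for small balls first, and then for larger and larger balls. Larger balls are less numerous, so the logarithmic loss shrinks at each step, and it is a constant for balls of radius comparable to $n$. Rotation invariance is used here.

Third, since the total variance is at most $1$, the cluster of $S$ cannot cross many such balls without meeting $T$. This is the input needed for a dynamic renormalization.

Bounding pivotal probabilities through the martingale of an exploration is an idea that goes back to \cite{AKN,SS}. The final renormalization follows the scheme of \cite{GM} in the form given in \cite{KN,OAI}.

\begin{remark}
The exponent $\zeta$ given by the proof is very small. The argument does not apply as it stands to $\bbZ^d$, which lacks rotation invariance. Nor does it cover the vacant set studied in \cite{DRT20}: there, a ball touching the explored cluster may block an unrelated channel without being pivotal.
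\end{remark}

\paragraph{Organization of the article} Section~\ref{sec:back} sets up notation and elementary estimates. Sections~\ref{sec:explo}, \ref{sec:scales} and \ref{sec:renorm} carry out the three parts above.

\section{Background}\label{sec:back}

From now on $p\in[p_0,1-p_0]$, and $n$ is a large $\zeta$-regular scale with $\zeta\le\frac14$. Constants $c,C$ depend only on $d$ and $p_0$, and may change from line to line. We set
\[
\vartheta:=\theta_n(p),\qquad \ell:=n^{1/4},\qquad \B(A,s):=\bigcup_{x\in A}\B(x,s),
\]
and write $|A|$ for Lebesgue measure.

\paragraph{Environments} We need to allow boundary conditions. A \emph{configuration} $\omega=(\omega^{\rm b},\omega^{\rm w})$ consists of a finite set of black nuclei and a closed set of white nuclei whose complement is bounded. Let $\rho_\omega(y)$ be the distance from $y$ to $\omega^{\rm b}\cup\omega^{\rm w}$. The point $y$ is black if $\dist(y,\omega^{\rm b})\le\dist(y,\omega^{\rm w})$. The black set is the union of the compact convex \emph{cells} $\{y:\|y-z\|\le\rho_\omega(y)\}$, $z\in\omega^{\rm b}$.

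For a closed set $F$, \emph{whitening} $F$ produces the configuration
\[
\omega^F:=(\omega^{\rm b}\setminus F,\ \omega^{\rm w}\cup F).
\]
Its black set avoids $F$ and decreases when $F$ increases.

An \emph{environment} consists of a configuration $\omega_0$ and a bounded Borel set $U$. Its random configuration $\omega$ is obtained by adding to $\omega_0$ the colored Poisson process $\eta$ restricted to $U$. We write $\bbP$ for its law. Whitening a set turns an environment into another one.

A set is \emph{fresh} if it is contained in $U$ and contains no nucleus of $\omega_0$. If $O$ is open and fresh, then $\omega^{\bbR^d\setminus O}$ depends only on $\eta\cap O$. It therefore has the same law as in the original model, in which we regard every set as fresh.

\begin{lemma}[Locality]\label{lem:loc}
Let $H$ be closed. Suppose that $\B(\partial H,3\ell)$ is fresh and lies in a ball of radius $2n$. With probability at least $1-n^{-3}$, every point at distance at least $3\ell$ from $H$ has the same color in $\omega$ and in $\omega^H$.
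\end{lemma}

\begin{proof}
Tile space by cubes of diameter $\ell/2$. With probability at least $1-Cn^de^{-c\ell^d}$, each cube inside $\B(\partial H,3\ell)$ contains a point of $\eta$. Suppose that $\rho_\omega(y)\ge\dist(y,H)\ge3\ell$. Then the open ball of radius $\dist(y,H)$ about $y$ has no nucleus, and it contains one of these cubes, a contradiction. So $\rho_\omega(y)<\dist(y,H)$, and whitening $H$ does not change the nearest nuclei of $y$.
\end{proof}

\paragraph{FKG inequality and isotropy} Events that are increasing in the black nuclei and decreasing in the white ones are positively correlated, and so are their complements \cite[Chapter 20]{LP}.

Let $\Xi$ be a random closed subset of a sphere, whose law is invariant under rotations. Let $\sigma$ be the uniform probability measure on this sphere. Applying a uniform rotation to one point of $\Xi$ shows that for every Borel set $G$,
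\begin{equation}\label{eq:iso}\tag{Iso}
\bbP[\Xi\cap G\ne\emptyset]\ge\bbP[\Xi\neq\emptyset]\,\sigma(G).
\end{equation}

\paragraph{The density of a cluster in a ball} Let $S$ be compact and $T$ closed. Let $\mathbf C_T$ be the union of the black components that meet $T$. Define
\[
\mu_T(x,s):=\frac{|\mathbf C_T\cap\B(x,s)|}{\vartheta\,|\B(x,s)|},\qquad X_T(x,s):=1-e^{-\mu_T(x,s)},
\]
\[
h_T(x,s):=\bbE[X_T(x,s)],\qquad h_{S,T}(x,s):=\bbE[X_T(x,s)\one_{S\nlr T}].
\]
Both $h_T$ and $h_{S,T}$ are continuous in $x$, and $h_{S,T}\ge h_T-\bbP[S\lr T]$. If $\calG$ is an independent homogeneous Poisson process on $\B(x,s)$ with $1/\vartheta$ points on average, then
\begin{equation}\label{eq:ghost}
h_T(x,s)=\bbP[\calG\lr T].
\end{equation}

Since $1-e^{-\mu}\ge\mu/(1+\mu)$, the Cauchy--Schwarz inequality gives, for every random variable $\mu\ge0$ and every event $D$,
\begin{equation}\label{eq:CS}
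\bbE[(1-e^{-\mu})\one_D]\ge\frac{\bbE[\mu\one_D]^2}{\bbE[\mu+\mu^2]}.
\end{equation}

We next bound second moments. In the original model, if $\|y-y'\|\ge4u$ then
\begin{equation}\label{eq:pair}
\bbP_p[y\lr\partial\B(y,u),\ y'\lr\partial\B(y',u)]\le\theta_u(p)^2+Ce^{-cu^d}.
\end{equation}
Indeed, for each of the two events, whiten the complement of the open ball of radius $2u$ about its center. The new events are independent and have probability at most $\theta_u(p)$. They differ from the old ones only if some point of $\B(y,u)\cup\B(y',u)$ is at distance at least $u$ from $\eta$.

Let $\mm(x,s,s')$ be the proportion of points $y\in\B(x,s)$ such that $y\lr\partial\B(y,s')$ in the original model. Its mean is $\theta_{s'}(p)$.

\begin{lemma}\label{lem:mom}
Let $\sqrt n\le s\le n/30$.
\begin{enumerate}[label=\textup{(\alph*)},noitemsep]
\item For $s'\ge s$, we have $\bbE_p[\mm(x,s,s')^2]\le C(n/s)^{2\zeta}\vartheta^2$.
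\item In any environment in which $\B(x,30s)$ is fresh and avoids $T$, for every event $D$,
\[
\bbE[X_T(x,s)\one_D]\ge c\,(s/n)^{2\zeta}\,\bbE[\mu_T(x,s)\one_D]^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply \eqref{eq:pair} with $u=\|y-y'\|/4$, use \eqref{eq:reg}, and average over $y,y'\in\B(x,s)$. The main term gives the stated bound because $2\zeta<d$. The error term gives $Cs^{-d}\le C\vartheta^2$.

For (b), every $y\in\mathbf C_T\cap\B(x,s)$ is connected to $\partial\B(y,10s)$. Apply Lemma~\ref{lem:loc} to the complement of the open ball of radius $20s$ about $x$. It shows that $\vartheta\mu_T(x,s)\le\mm(x,s,10s)$, in a coupling with the original model, outside an event of probability $n^{-3}$. Hence $\bbE[\mu_T(x,s)^2]\le C(n/s)^{2\zeta}$, and \eqref{eq:CS} concludes.
\end{proof}

\section{An inequality for the exploration of a cluster}\label{sec:explo}

In this section we fix an environment, a compact set $S$ and a closed set $T$. We put $D:=\{S\nlr T\}$.

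\subsection{The explored region}

For a closed set $F$, let $K_F$ be the union of the black components of $\omega^F$ that meet $S$. Define
\[
Z_F:=\bigcup_{y\in S\cup K_F}\B\big(y,\rho_{\omega^F}(y)\big),\qquad
\calF_F:=\sigma(\eta\cap Z_F),\qquad
\calV(F):=\var\big(\bbP[D\mid\calF_F]\big).
\]
Thus $Z_F$ is the region that must be examined to find the cluster of $S$ while keeping out of $F$. Note that
\begin{equation}\label{eq:VP}
\calV(F)\le\var(\one_D)\le\bbP[S\lr T].
\end{equation}

\begin{lemma}\label{lem:stop}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},noitemsep]
\item Replacing $\eta\setminus Z_F$ by any finite colored subset of $U\setminus Z_F$ changes neither $K_F$ nor $Z_F$.
\item Conditionally on $\calF_F$, the process $\eta\setminus Z_F$ is a colored Poisson process on $U\setminus Z_F$. The conditional law of $\omega$ is therefore again that of an environment.
\item A fresh set contained in the interior of $F$ and disjoint from $S$ is still fresh in this environment.
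\item If $F'\subset F$, then $\calF_F\subset\calF_{F'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The set $Z_F$ is compact, so the finitely many modified nuclei are at positive distance from it. Hence there is a neighborhood $O$ of $S\cup K_F$ in which every point keeps the same nearest nuclei. Shrink $O$ so that it meets no other black component of $\omega^F$. Then the black part of $O$ is $K_F$ both before and after the modification, and the claim follows.

(b) This is the Markov property of stopping sets, which follows from (a) and the multivariate Mecke formula; see \cite[Appendix]{LPY}.

(c) We have $\rho_{\omega^F}(y)\le\dist(y,F)$ and $K_F\cap F=\emptyset$. So $Z_F$ meets the interior of $F$ only at points of $S$.

(d) Both $K_F$ and $\rho_{\omega^F}$ increase when $F$ decreases, so $Z_F\subset Z_{F'}$. By (a), $Z_F$ can be computed from $\eta\cap Z_{F'}$.
\end{proof}

Let $F_0\supset F_1\supset\dots\supset F_m\supset F$ be closed sets. Write $\calV_j$ for the value of $\calV(F_j)$ in the environment obtained by conditioning on $\calF_{F_{j-1}}$. Orthogonality of martingale increments gives
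\begin{equation}\label{eq:add}
\calV(F)\ge\sum_{j=1}^m\bbE[\calV_j].
\end{equation}

\subsection{Stability of the cluster of the target}

The next lemma says that an exploration which reveals little about $D$ also reveals little about the cluster of $T$, simultaneously for many observables.

\begin{lemma}\label{lem:key}
Let $Y_i=g_i(\mathbf C_T)\one_D$ for $1\le i\le N$, where the $g_i$ are measurable with values in $[0,1]$. For every closed set $F$, every $u>0$ and every $\delta\in(0,\frac12]$,
\[
\bbP\big[\exists i:\ \bbE[Y_i\mid\calF_F]\le\bbE[Y_i]-u\big]\le\frac{24\log(N/\delta)}{p(1-p)u^2}\,\calV(F)+\delta .
\]
\end{lemma}

\begin{proof}
Fix $\ep\in(0,1)$. Add to $\eta$ an independent Poisson process of \emph{void} points of intensity $\ep^{-1}-1$ on $U$. Let $\calY$ be the set of positions of all these points, which we call \emph{sites}. Given $\calY$, the sites are independently black, white or void, with probabilities $\ep p$, $\ep(1-p)$ and $1-\ep$. We work conditionally on $\calY$ until the last step.

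\smallskip\noindent\emph{The algorithm.} At each step, let $\omega_-$ be the configuration in which the queried sites have their true states and all other sites are white. If some unqueried site lies in $Z_F(\omega_-)$, query the first one in a fixed order. Otherwise stop.

We have $K_F(\omega_-)\subset K_F(\omega)$, and every nucleus of $\omega$ is located at a nucleus of $\omega_-$. Hence $Z_F(\omega_-)\subset Z_F(\omega)$ at all times. When the algorithm stops, these two sets are equal by Lemma~\ref{lem:stop}(a). So the algorithm queries exactly the sites of $Z_F$, and its final $\sigma$-field is $\sigma(\calY)\vee\calF_F$.

\smallskip\noindent\emph{The increments.} Let $y$ be the site queried at step $t$. Fix the states of the other unqueried sites. Let $\omega_{\rm b},\omega_\circ,\omega_{\rm w}$ be the three configurations in which $y$ is black, void or white. Call $y$ \emph{pivotal} if $D$ holds in $\omega_{\rm w}$ and fails in $\omega_{\rm b}$. We claim that if $y$ is not pivotal, then $Y_i$ takes the same value in all three configurations.

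If $D$ fails in $\omega_{\rm w}$, it fails in all three, and $Y_i=0$. Suppose instead that $D$ holds in $\omega_{\rm b}$. Since $y\in Z_F(\omega_-)$, there is a point $x\in S\cup K_F(\omega_-)$ with
\[
\|x-y\|\le\rho_{\omega_-}(x)\le\rho_{\omega_{\rm b}}(x).
\]
The cell $V$ of $y$ in $\omega_{\rm b}$ therefore contains $x$, and so it is connected to $S$. As $D$ holds, $\mathbf C_T(\omega_{\rm b})$ avoids $V$. The three configurations have the same colors outside $V$, and $\omega_{\rm b}$ has the largest black set. Thus $\mathbf C_T$ is the same in all three, and $D$ holds in all three. This proves the claim.

Let $\pi_t$ be the probability that $y$ is pivotal, given the first $t-1$ steps. Let $\Delta^i_t$ be the increment at step $t$ of the conditional expectation of $Y_i$. By the claim, the three possible values of this conditional expectation differ pairwise by at most $\pi_t$. So $|\Delta^i_t|\le\pi_t$ if $y$ is not void, and $|\Delta_t^i|\le\ep\pi_t$ if it is void. The conditional variance $v_t^i$ of $\Delta^i_t$ is at most $\ep\pi_t^2$. Therefore, for every $i$,
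\begin{equation}\label{eq:clock}
\sum_t\big((\Delta^i_t)^2+v_t^i\big)\le\Theta:=\sum_t\pi_t^2\,\big(\one_{\text{the $t$-th site is not void}}+2\ep\big).
\end{equation}

For the event $D$ itself, the outcomes black and white lead to conditional probabilities that differ by exactly $\pi_t$. The corresponding increment has conditional variance at least $\ep p(1-p)\pi_t^2$. Summing over $t$ and averaging over $\calY$,
\begin{equation}\label{eq:meanclock}
\bbE[\Theta]=3\,\bbE\Big[\sum_t\ep\pi_t^2\Big]\le\frac{3\,\calV_\ep}{p(1-p)},\qquad\text{where }\calV_\ep:=\var\big(\bbP[D\mid\calY,\calF_F]\big).
\end{equation}

\smallskip\noindent\emph{Concentration.} We use a self-normalized bound as in \cite{BT}. The inequality $e^{x-x^2/2}\le1+x+x^2/2$ holds for all real $x$. It shows that for $\lambda>0$, the partial products of
\[
\exp\Big(-\lambda\Delta_t^i-\tfrac{\lambda^2}2\big((\Delta_t^i)^2+v^i_t\big)\Big)
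\]
form a supermartingale. By \eqref{eq:clock}, for every $v>0$,
\[
\bbP\Big[\sum_t\Delta_t^i\le-u/2,\ \Theta\le v\Big]\le e^{-u^2/(8v)}.
\]
Choose $v=u^2/(8\log(N/\delta))$. A union bound over $i$, Markov's inequality and \eqref{eq:meanclock} give
\begin{equation}\label{eq:discrete}
\bbP\big[\exists i:\ \bbE[Y_i\mid\calY,\calF_F]\le\bbE[Y_i\mid\calY]-u/2\big]\le\frac{24\log(N/\delta)}{p(1-p)u^2}\,\calV_\ep+\delta .
\end{equation}

\smallskip\noindent\emph{The limit $\ep\to0$.} Let $Y$ be a function of $\eta$ with values in $[0,1]$. Then $\var(\bbE[Y\mid\calY])$ is the covariance of $Y(\eta)$ and $Y(\eta')$, where $\eta,\eta'$ come from two independent assignments of states to $\calY$. The sites that are non-void in both assignments form a Poisson process of intensity $\ep$. So $(\eta,\eta')$ is within total variation distance $2\ep|U|$ of an independent pair, and $\bbE[Y\mid\calY]\to\bbE[Y]$ in $L^2$.

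The same argument on $U\setminus Z_F$, conditionally on $\calF_F$, gives $\bbE[Y\mid\calY,\calF_F]\to\bbE[Y\mid\calF_F]$ in $L^2$. In particular $\calV_\ep\to\calV(F)$. Letting $\ep\to0$ in \eqref{eq:discrete} proves the lemma.
\end{proof}

As a first consequence, we get a version of \eqref{eq:KN} with a logarithmic loss.

\begin{corollary}\label{cor:glue}
Let $A$ be a non-empty finite set, let $u\in(0,1]$ and $\delta\in(0,\frac12]$, and put $\Lambda:=\log(\#A/\delta)$.
\begin{enumerate}[label=\textup{(\alph*)},noitemsep]
\item If $\bbP[y\lr T,\,S\nlr T]\ge u$ for all $y\in A$, then $\calV(F)\ge cu^2\Lambda^{-1}(\bbP[S\lr A\text{ in }\omega^F]-\delta)$.
\item If $\bbP[y\lr T]\ge u$ for all $y\in A$, then $\bbP[S\lr T]\ge cu^2\Lambda^{-1}(\bbP[S\lr A]-\delta)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), apply Lemma~\ref{lem:key} to the variables $\one_{y\lr T}\one_D$, $y\in A$. The conditional expectation of such a variable vanishes on the $\calF_F$-measurable event $\{y\in K_F\}$. Item (b) is clear if $\bbP[S\lr T]\ge u/2$. Otherwise it follows from (a), with $u/2$ and $F=\emptyset$, and from \eqref{eq:VP}.
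\end{proof}

\section{Induction on scales}\label{sec:scales}

Given an environment and sets $S,T,F$, call a point $z$ \emph{$w$-admissible} if $\B(z,30w)$ is fresh and avoids $S\cup T\cup F$. Whenever we consider a family of admissible points, we require these balls to lie in a common ball of radius $n$.

\begin{proposition}\label{prop:cost}
There exist $\alpha,\zeta_0>0$ and $r_0$, depending only on $d$ and $p_0$, such that the following holds if $\zeta\le\zeta_0$, $n$ is large, $r\in[r_0,\sqrt n]$ and $w=n/r$.

\smallskip\noindent
$(\mathrm P_r)$\quad Consider any environment, compact set $S$, and closed sets $T$ and $F$. If $\calC$ is a finite set of $w$-admissible points with $h_{S,T}(z,w)\ge r^{-\alpha}$ for all $z\in\calC$, then
\[
\calV(F)\ge r^{-1/2}\Big(\bbP\big[S\lr\B(\calC,w)\text{ in }\omega^F\big]-\frac1r\Big).
\]
\end{proposition}

\paragraph{Parameters} We shall choose $\beta\ge4$ depending only on $d$, and set
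\[
\alpha:=\frac1{4\beta},\qquad\zeta_0:=\frac\alpha{2\beta},\qquad r':=r^\beta,\qquad w':=n/r'.
\]
We prove $(\mathrm P_r)$ directly when $r\ge n^{1/(2\beta)}$. For smaller $r$, we deduce it from $(\mathrm P_{r'})$. Together these two statements give the proposition.

We write $r^{-O(\alpha)}$ for a quantity that is at least $r^{-K\alpha}$, where $K$ depends only on $d$ and \emph{not} on $\beta$. This notation absorbs the following losses:
\begin{itemize}[noitemsep]
\item the factor $(r')^{2\zeta}\le r^\alpha$;
\item the factor $1/\vartheta\le n^\zeta$, which is at most $r^\alpha$ when $r\ge n^{1/(2\beta)}$;
\item constants and multiples of $\log r$, even those depending on $\beta$, since we choose $r_0$ large after $\beta$.
\end{itemize}
Only finitely many values of $K$ occur below, and we fix $\beta$ to be the largest of them plus $4$. Every quantity $r^{-O(\alpha)}$ in the proof is then at least $r^{-(\beta-4)\alpha}\ge r^{-1/4}$.

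In both parts of the proof, we write $a:=\bbP[S\lr\B(\calC,w)\text{ in }\omega^F]$ and assume that $a\ge1/r$. It suffices to show that $\calV(F)\ge r^{-O(\alpha)}a$. Additive errors of order $1/r'\le r^{-4}$ or $n^{-3}$ are then negligible.

\subsection{Small balls}

Here $n^{1/(2\beta)}\le r\le\sqrt n$. We shall apply Corollary~\ref{cor:glue} twice, to fine nets of points. Put $\delta_*:=n^{-d-5}$. The following claim ensures that clusters contain net points.

\paragraph{Claim.} \emph{Let $O$ be a fresh open set inside a ball of radius $n$. With probability at least $1-n^{-3}$, the following holds for every point $x$ and every black path $\gamma$ with $\B(\gamma,10\ell)\subset O$. For all $s\in\{\|y-x\|:y\in\gamma\}$ outside a set of measure $1$, the black component of $\gamma$ contains a ball of radius $\delta_*$ centered on $\partial\B(x,s)$.}

\begin{proof}[Proof of the claim]
With probability at least $1-Cn^{-2d}$, the set $\eta\cap O$ has at most $n^{d+1}$ points, these are at mutual distance at least $2n^{-3}$, and every ball of radius $\ell$ inside $O$ contains one of them. A cell $V$ that meets $\gamma$ then has its nucleus $z$ in $\eta\cap O$, and $\B(z,n^{-3})\subset V\subset\B(z,\ell)$.

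Let $V'$ be the image of $V$ under the homothety of center $z$ and ratio $1-n^{-d-2}$. By convexity, $\B(V',\delta_*)\subset V$. The distances from $x$ to the points of $V$ form an interval, and those to the points of $V'$ cover this interval up to a length $2\ell n^{-d-2}$. Summing over the cells proves the claim.
\end{proof}

\begin{proof}[Proof of $(\mathrm P_r)$ for $r\ge n^{1/(2\beta)}$]
Put $u:=\vartheta r^{-\alpha}/2=r^{-O(\alpha)}$. Since $X_T\le\mu_T$, the average of $\bbP[y\lr T,\,S\nlr T]$ over $y\in\B(z,w)$ is at least $2u$ for each $z\in\calC$. Hence the set
\[
G_z:=\{y\in\B(z,w):\bbP[y\lr T,\,S\nlr T]\ge u\}
\]
has measure at least $u|\B(z,w)|$. Let $A$ be a maximal $\delta_*$-separated subset of $\bigcup_zG_z$. Let $A'$ be a maximal $\delta_*$-separated subset of the union of the annuli $\{2w\le\|x-z\|\le3w\}$, $z\in\calC$. Both sets have at most $n^C$ points.

Fix $x\in A'$, and a center $z$ whose annulus contains $x$. Whiten the complement of the open ball of radius $10w$ about $x$. The resulting configuration is invariant under rotations about $x$, and its black set is contained in that of $\omega^F$. By Lemma~\ref{lem:loc} and the claim, with probability at least $\vartheta/2$ the following occurs: for all $s\in[w,4w]$ outside a set of measure $1$, the component of $x$ contains a ball of radius $\delta_*$ centered on $\partial\B(x,s)$.

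The proportion of $\partial\B(x,s)$ occupied by $G_z$, averaged over $s\in[w,4w]$, is at least $cu$. If such a ball is centered in $G_z$, it contains a point of $A$. Applying \eqref{eq:iso} for each $s$ and averaging, we get
\[
\bbP[x\lr A\text{ in }\omega^F]\ge\frac\vartheta2\Big(cu-\frac1{3w}\Big)=r^{-O(\alpha)}.
\]

A path from $S$ to $\B(\calC,w)$ crosses one of the annuli. So the claim gives $\bbP[S\lr A'\text{ in }\omega^F]\ge a-n^{-3}$. Apply Corollary~\ref{cor:glue}(b), after whitening $F$, with the finite set $A'$, the target $A$ and $\delta=n^{-3}$. This yields
\[
\bbP[S\lr A\text{ in }\omega^F]\ge r^{-O(\alpha)}a.
\]
Corollary~\ref{cor:glue}(a), applied to $A$ and $T$, now gives $\calV(F)\ge r^{-O(\alpha)}a$.
\end{proof}

\subsection{Two consequences of the induction hypothesis}

For the rest of Section~\ref{sec:scales}, we assume that $r_0\le r<n^{1/(2\beta)}$ and that $(\mathrm P_{r'})$ holds. Note that $w'\ge\sqrt n$.

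The first lemma adds up the variance over many thin layers. Its point is that the factor $(r')^{-1/2}$ in $(\mathrm P_{r'})$ is replaced by a logarithm.

\begin{lemma}\label{lem:amp}
Consider an environment and sets $S,T,F$. Let $u\ge2(r')^{-\alpha}$, and let $\calH$ be a compact set of $w'$-admissible points $x$ with $h_{S,T}(x,w')\ge u$. Let $f:\bbR^d\to\bbR$ be $1$-Lipschitz, and let $I$ be a bounded interval of length at least $w$. Put
\[
F_t:=F\cup\{f\ge t+40w'\},\qquad q(t):=\bbP\big[S\lr\calH\cap\{f=t\}\text{ in }\omega^{F_t}\big],
\]
and let $\bar q$ be the average of $q$ over $I$. Then, with $c$ allowed to depend on $\beta$,
\[
\calV(F)\ge\frac{cu^2}{\log r}\Big(\bar q-\frac4{r'}\Big).
\]
\end{lemma}

\begin{proof}
Let $M:=|I|/(80w')$. Since $\beta\ge4$, we have $M\ge r^{\beta-1}/80\ge(r')^{1/2}$. Averaging over the offset, we find an arithmetic progression $t_1<\dots<t_m$ in $I$, of step $80w'$, with $m\le2M$ and $\sum_jq(t_j)\ge M\bar q$. Put $t_0:=t_1-80w'$.

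Let $\calC_j$ be a maximal $w'$-separated subset of $\calH\cap\{f=t_j\}$. It has at most $(3r')^d$ points. For $x\in\calC_j$, the ball $\B(x,30w')$ lies in the interior of $F_{t_{j-1}}$ and avoids $F_{t_j}$. By Lemma~\ref{lem:stop}(c), $x$ is $w'$-admissible for $S,T,F_{t_j}$ in the environment obtained by conditioning on $\calF_{F_{t_{j-1}}}$.

Let $E_j$ be the event that, in this conditional environment, $h_{S,T}(x,w')\le u/2$ for some $x\in\calC_j$. Lemma~\ref{lem:key} with $\delta=1/r'$, together with $\calV(F_{t_{j-1}})\le\calV(F)$, gives
\[
\bbP[E_j]\le Cu^{-2}(\log r)\,\calV(F)+1/r'.
\]
Outside $E_j$ we may apply $(\mathrm P_{r'})$ to $\calC_j$ in the conditional environment. Since $\B(\calC_j,w')$ contains $\calH\cap\{f=t_j\}$, we obtain from \eqref{eq:add} that
\[
\calV(F)\ge(r')^{-1/2}\sum_{j=1}^m\Big(q(t_j)-\bbP[E_j]-\frac1{r'}\Big)\ge(r')^{-1/2}M\Big(\bar q-\frac4{r'}-2Cu^{-2}(\log r)\calV(F)\Big).
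\]
As $(r')^{-1/2}M\ge1$, the last bracket is at most $\calV(F)$. Rearranging proves the lemma.
\end{proof}

The second lemma is a weak Harnack inequality. It turns a bound on an average of $h_T$ into a bound at every point.

\begin{lemma}\label{lem:harnack}
Suppose that $\B(z,4w)$ is fresh and avoids $T$. Suppose also that the average of $h_T(\cdot,w')$ over $\B(z,w/2)$ is at least $u$, where $u\ge r^{-(\beta-1)\alpha}$. Then
\[
h_T(x,w')\ge u^3r^{-2\alpha}\qquad\text{for every }x\in\B(z,3w/2).
\]
\end{lemma}

\begin{proof}
Fix $x\in\B(z,3w/2)$, and let
\[
\calH:=\{y\in\B(z,w/2):\ h_T(y,w')\ge u/2,\ \|y-x\|\ge40w'\}.
\]
This set occupies a proportion at least $u/4$ of $\B(z,w/2)$.

We use Lemma~\ref{lem:amp} with $F=\emptyset$, $f(y)=\|y-x\|$ and $I=[40w',2w]$. The set $S$ is a realization of the Poisson process $\calG$ on $\B(x,w')$ from \eqref{eq:ghost}. Write $\bar q_S$ for the corresponding value of $\bar q$. For every realization $S$,
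\begin{equation}\label{eq:har}
\bbP[S\lr T]\ge\frac{cu^2}{\log r}\Big(\bar q_S-\frac4{r'}\Big).
\end{equation}
This is clear if $\bbP[S\lr T]\ge u/4$. Otherwise $h_{S,T}(\cdot,w')\ge u/4\ge2(r')^{-\alpha}$ on $\calH$, and \eqref{eq:har} follows from Lemma~\ref{lem:amp} and \eqref{eq:VP}.

It remains to bound the mean of $\bar q_\calG$. In the original model, some point $y\in\calG$ is connected to $\partial\B(y,3w)$ with probability
\[
\bbE_p\big[1-e^{-\mm(x,w',3w)/\vartheta}\big]\ge c(r')^{-2\zeta}\ge cr^{-\alpha},
\]
by \eqref{eq:CS}, Lemma~\ref{lem:mom}(a) and $\theta_{3w}(p)\ge\vartheta$. For $t\in I$, the configuration $\omega^{F_t}$ has the same law as in the original model. By Lemma~\ref{lem:loc}, $\calG$ is connected to $\partial\B(x,t)$ in $\omega^{F_t}$ with probability at least $cr^{-\alpha}$.

The pair $(\calG,\omega^{F_t})$ is invariant under rotations about $x$. Applying \eqref{eq:iso} and averaging over $t$ gives $\bbE[\bar q_\calG]\ge cur^{-\alpha}$. We conclude by averaging \eqref{eq:har} over $\calG$ and using \eqref{eq:ghost}.
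\end{proof}

\subsection{The induction step}

We now prove $(\mathrm P_r)$. The plan is to apply Lemma~\ref{lem:amp} to the spheres around the points of $\calC$. For this we must show that the cluster of $S$, stopped at such a sphere, may reach it at a place where $h_{S,T}(\cdot,w')$ is large. We do so by treating these places as a new target.

\paragraph{Step 1: preparation.} Take a maximal $w$-separated subset of $\calC$, and split it into $C$ classes that are each $100w$-separated. Keeping the best class, we may assume that $\calC$ is $100w$-separated and that the event
\[
\calR:=\{S\lr\B(\calC,2w)\text{ in }\omega^F\}
\]
has probability at least $ca$. On $\calR$, there is a center $z\in\calC$ such that $S$ is joined to $\partial\B(z,9w)$ by a path which is black in $\omega^F$ and avoids the interior of $\B(\calC,9w)$. Let $z_*$ be the first such center in a fixed order.

For $z\in\calC$, the variable $X_T(z,w)$ is at most $\mu_T(z,w)$, which is at most $2^d$ times the average of $\mu_T(\cdot,w')$ over $\B(z,2w)$. By Lemma~\ref{lem:mom}(b) and Jensen's inequality, the average of $h_{S,T}(\cdot,w')$ over $\B(z,2w)$ is therefore $r^{-O(\alpha)}$. So there is a compact set $\calH_z\subset\B(z,2w)$, of measure $r^{-O(\alpha)}w^d$, on which $h_{S,T}(\cdot,w')\ge r^{-O(\alpha)}$.

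Passing to polar coordinates, we find $\kappa=r^{-O(\alpha)}$ such that for each $z\in\calC$, the set
\[
J_z:=\{t\in[\kappa w,2w]:\ \calH_z\text{ occupies a proportion at least $\kappa$ of }\partial\B(z,t)\}
\]
has measure at least $\kappa w$. For $t\in[0,2w]$, define
\[
\calC_t:=\{z\in\calC:t\in J_z\},\qquad T_t:=\bigcup_{z\in\calC_t}\calH_z\cap\partial\B(z,t),\qquad F^t:=F\cup\B(\calC,t-40w'),
\]
where balls of negative radius are empty. Put $a_t:=\bbP[\calR\cap\{z_*\in\calC_t\}]$. By Fubini's theorem,
\begin{equation}\label{eq:at}
\frac1{2w}\int_0^{2w}a_t\,dt\ge c\kappa a .
\end{equation}

In Steps 2 and 3 we fix $t$ with $\calC_t\neq\emptyset$. We work in the environment obtained by whitening $F^t$, with target $T_t$.

\paragraph{Step 2: the new target is visible from a whole annulus.} We claim that for every $z\in\calC_t$,
\begin{equation}\label{eq:annulus}
h_{T_t}(x,w')\ge r^{-O(\alpha)}\qquad\text{whenever }9w\le\|x-z\|\le11w.
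\end{equation}

Let $y$ satisfy $9w\le\|y-z\|\le11w$. In the original model, $y$ is connected to the sphere $\partial\B(y,\|y-z\|)$, inside the ball that it bounds, with probability at least $\vartheta$. By \eqref{eq:iso}, such a connection ends in $\B(z,t)$ with probability at least $c\kappa^{d-1}\vartheta$. Stop the path at its first visit to $\B(z,t)$. It then stays in $\B(z,22w)$ and does not enter the interior of $\B(z,t)$.

Whiten everything outside the open annulus of radii $t-40w'$ and $30w$ about $z$. By Lemma~\ref{lem:loc}, $y$ is still connected to $\partial\B(z,t)$ with probability at least $c\kappa^{d-1}\vartheta$. This whitened configuration is invariant under rotations about $z$, and its black set is contained in that of $\omega^{F^t}$. Hence, if $y$ is random with a law invariant under rotations about $z$, then \eqref{eq:iso} gives
\[
\bbP[y\lr T_t]\ge c\kappa^d\vartheta.
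\]

Apply this with $z'$ uniform on $\partial\B(z,10w)$, $x$ uniform in $\B(z',w/2)$ and $y$ uniform in $\B(x,w')$. We find some $z'\in\partial\B(z,10w)$ for which the average of $\bbE[\mu_{T_t}(\cdot,w')]$ over $\B(z',w/2)$ is at least $c\kappa^d$. By Lemma~\ref{lem:mom}(b) and Jensen's inequality, the average of $h_{T_t}(\cdot,w')$ over this ball is $r^{-O(\alpha)}$.

All balls of radius $4w$ centered on $\partial\B(z,10w)$ are fresh and avoid $T_t$. Lemma~\ref{lem:harnack} thus gives a lower bound on $h_{T_t}(\cdot,w')$ throughout $\B(z',3w/2)$. This ball contains $\B(z'',w/2)$ whenever $\|z''-z'\|\le w$. Since $d\ge2$, any two points of $\partial\B(z,10w)$ are linked on this sphere by at most $32$ steps of length at most $w$. So at most $33$ successive applications of Lemma~\ref{lem:harnack} prove \eqref{eq:annulus}.

\paragraph{Step 3: reaching the new target.} We claim that
\begin{equation}\label{eq:reach}
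\bbP[S\lr T_t\text{ in }\omega^{F^t}]\ge r^{-O(\alpha)}\Big(a_t-\frac5{r'}\Big).
\end{equation}
This is clear if the left-hand side is at least half of the lower bound in \eqref{eq:annulus}. Otherwise $h_{S,T_t}(\cdot,w')\ge r^{-O(\alpha)}$ on the union $\calH$ of the annuli in \eqref{eq:annulus}. Apply Lemma~\ref{lem:amp} in the present environment, with target $T_t$, the empty set in the role of $F$, $f=-\dist(\cdot,\calC_t)$ and $I=[-11w,-9w]$.

Let $s\in[9w,11w]$. On $\calR\cap\{z_*\in\calC_t\}$, stop the path that defines $z_*$ when it first comes at distance $s$ from $\calC_t$. The stopped path ends in $\calH$, and it stays at distance at least $40w'$ from $\B(\calC,t-40w')\cup\B(\calC_t,s-40w')$. By Lemma~\ref{lem:loc}, $q(-s)\ge a_t-n^{-3}$. Lemma~\ref{lem:amp} and \eqref{eq:VP} now give \eqref{eq:reach}.

\paragraph{Step 4: conclusion.} Return to the given environment and the target $T$. Apply Lemma~\ref{lem:amp} with $\calH=\bigcup_{z\in\calC}\calH_z$, $f=-\dist(\cdot,\calC)$ and $I=[-2w,0]$. The set whitened at level $-t$ is $F^t$, and $\calH\cap\{f=-t\}$ contains $T_t$. So $q(-t)$ is at least the left-hand side of \eqref{eq:reach}; that inequality is trivial when $\calC_t=\emptyset$.

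By \eqref{eq:at} we get $\bar q\ge r^{-O(\alpha)}a$, and hence $\calV(F)\ge r^{-O(\alpha)}a$. This proves $(\mathrm P_r)$ and completes the proof of Proposition~\ref{prop:cost}. \qed

\section{Renormalization}\label{sec:renorm}

In this section we prove Proposition~\ref{prop:main}. Put $L:=n/2$. We shall use Proposition~\ref{prop:cost} with a large value of $r$ that does not depend on $n$. Note that a $\zeta$-regular scale is $\zeta'$-regular for every $\zeta'\ge\zeta$.

\subsection{Extending a connection}

We first show that when $\zeta$ is small, the cluster of a macroscopic target has a substantial density in macroscopic balls, with high probability.

\begin{lemma}\label{lem:dense}
There exists $c_*=c_*(d)>0$ such that for every $r\ge100$ and $\ep>0$, the following holds if $\zeta$ is small enough and $n$ is large enough. Let $s=\|x-x'\|\in[L/2,3L/2]$ and $T=\B(x',L/10)$. In any environment in which $\B(x,s+L/10)$ is fresh,
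\[
\bbP[X_T(x,n/r)<c_*]\le\ep.
\]
\end{lemma}

\begin{proof}
Put $w=n/r$ and fix $k\ge1$. In the original model, let $\mm_1:=\mm(x,w,w/k)$ and $\mm_2:=\mm(x,w,n)\le\mm_1$. By \eqref{eq:reg},
\[
\bbE_p[\mm_1]\ge\vartheta\qquad\text{and}\qquad\bbE_p[\mm_1-\mm_2]\le((rk)^\zeta-1)\vartheta .
\]
To bound the variance of $\mm_1$, use \eqref{eq:pair} with $u=w/k$ for pairs at distance at least $4w/k$, and with $u=\|y-y'\|/4$ for the other pairs. This gives
\[
\var(\mm_1)\le Ck^{-d}(rk)^{2\zeta}\vartheta^2+Cw^{-d}+Ce^{-c(w/k)^d}.
\]
The last two terms are $o(\vartheta^2)$ as $n\to\infty$. By the inequalities of Chebyshev and Markov,
\begin{equation}\label{eq:conc}
\bbP_p[\mm_2<\vartheta/2]\le Ck^{-d}(rk)^{2\zeta}+4((rk)^\zeta-1)+o(1).
\end{equation}
We can make this as small as we like by taking $k$ large, then $\zeta$ small, then $n$ large.

Cover $\partial\B(x,s)$ by $J=J(d)$ rotated copies of the cap $T\cap\partial\B(x,s)$. Whiten the complement of the open ball of radius $s+L/10$ about $x$. Let $m_i$ be the proportion of points of $\B(x,w)$ that are then connected to the $i$-th cap. The $m_i$ have the same law. By Lemma~\ref{lem:loc}, $\sum_im_i\ge\mm_2$ outside an event of probability $n^{-3}$. The FKG inequality gives
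\[
\bbP\Big[m_1<\frac\vartheta{2J}\Big]^J\le\bbP_p[\mm_2<\vartheta/2]+n^{-3}.
\]
The whitened configuration has the same law in the given environment. The lemma follows with $c_*=1-e^{-1/(2J)}$.
\end{proof}

\begin{lemma}\label{lem:ext}
For every $\ep>0$, the following holds if $\zeta$ is small enough and $n$ is large enough. Let $\|x-x'\|=L$, and let $S$ be a compact set disjoint from $\B(x,3L/10)$. In any environment in which $\B(x,19L/10)$ is fresh,
\[
\bbP\big[S\lr\B(x,L/10),\ S\nlr\B(x',L/10)\big]\le\ep.
\]
\end{lemma}

\begin{proof}
Let $T:=\B(x',L/10)$, $D:=\{S\nlr T\}$, $\calR:=\{S\lr\B(x,L/10)\}$ and $\delta:=\ep/8$. Choose $r\ge r_0$ large, with $r^{-\alpha}\le c_*\delta$. Put $w=n/r$ and $M:=\lfloor r/1600\rfloor$. For $0\le j\le M$, define
\[
t_j:=L/5-80jw\in[L/10,L/5],\qquad F_j:=\B(x,t_j-40w).
\]
For $j\ge1$, let $\calC_j$ be a maximal $w$-separated subset of $\partial\B(x,t_j)$. By Lemma~\ref{lem:stop}(c), its points are $w$-admissible for $S,T,F_j$ after conditioning on $\calF_{F_{j-1}}$.

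Let $E$ be the event that $X_T(z,w)<c_*$ for some $z\in\bigcup_j\calC_j$. This union has at most $Cr^d$ points. By Lemma~\ref{lem:dense}, $\bbP[E]\le\delta^2$ if $\zeta$ is small and $n$ is large. Define
\[
G_j:=\big\{\bbP[D\mid\calF_{F_{j-1}}]\ge2\delta\big\}\cap\big\{\bbP[E\mid\calF_{F_{j-1}}]\le\delta\big\}.
\]
Then $\bbP[D\setminus G_j]\le3\delta$. On $G_j$, the conditional environment satisfies $h_{S,T}(z,w)\ge c_*\delta\ge r^{-\alpha}$ for all $z\in\calC_j$, so that $(\mathrm P_r)$ applies.

By Lemma~\ref{lem:loc}, the event $\calR$ implies $S\lr\B(\calC_j,w)$ in $\omega^{F_j}$, outside an event of probability $n^{-3}$. Therefore \eqref{eq:add} gives
\[
1\ge\calV(\emptyset)\ge Mr^{-1/2}\Big(\bbP[\calR\cap D]-3\delta-n^{-3}-\frac1r\Big).
\]
Since $r^{1/2}/M\to0$ as $r\to\infty$, the lemma follows if $r$ was chosen large enough.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

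Fix $\delta>0$ such that oriented site percolation on $\bbZ_+^2$ with density $1-2\delta$ survives with positive probability. Put $\ep:=\delta^2/10$. Choose $\zeta$ and $n_0$ so that Lemma~\ref{lem:dense}, with $r=100$, and Lemma~\ref{lem:ext} hold for this $\ep$.

View $\bbZ_+^2$ as a subset of $\bbR^2\times\{0\}^{d-2}$, and define
\[
R_v:=2nv+[-n,n]^d,\qquad Q_v:=\B(2nv,L/10),\qquad S:=\B(-\tfrac45Le_1,L/10).
\]
For a finite set $V\subset\bbZ_+^2$, write $\lr_V$ for connection after whitening the closure of the complement of $\bigcup_{v\in V}R_v$. This relation depends only on $\eta$ in these cubes, and it increases with $V$. It implies a connection inside the slab in the original model.

Let $v'=v+e$ with $e\in\{e_1,e_2\}$, and let $V$ contain neither $v$ nor $v'$. Fix $\eta$ arbitrarily in the cubes indexed by $V$. Apply Lemma~\ref{lem:ext} at the four points $2nv+iLe$, $0\le i\le3$. We obtain, for the conditional probability,
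\begin{equation}\label{eq:relay}
\bbP\big[S\lr_{V\cup\{v,v'\}}Q_v,\ S\nlr_{V\cup\{v,v'\}}Q_{v'}\big]\le4\ep .
\end{equation}
Lemma~\ref{lem:dense}, applied at the center of $S$, also gives $\bbP[S\lr_{\{0\}}Q_0]\ge1-\ep$.

Changing $p$ to $p'$ changes the law of $\eta$ in two cubes by at most $2(2n)^d|p-p'|$ in total variation. So for $p'$ close to $p$, the bound \eqref{eq:relay} holds with $5\ep$ in place of $4\ep$, uniformly in the fixed data, and $\bbP_{p'}[S\lr_{\{0\}}Q_0]\ge1-\delta$. From now on we work at $p'$.

We examine sites in order of increasing $v_1+v_2$. A site $v$ is examined if $v=0$, or if $v-e_1$ or $v-e_2$ has been declared open. Let $V$ be the set of sites examined before $v$. We maintain the following invariant: there is a set $V_0\subset V$ such that the event
\[
E_v:=\{S\lr_{V_0\cup\{v\}}Q_v\}
\]
has conditional probability at least $1-\delta$, given $\eta$ in the cubes indexed by $V$. This holds for $v=0$.

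To examine $v$, reveal $\eta\cap R_v$. Declare $v$ \emph{open} if $E_v$ occurs and if, for both $v'=v+e_1$ and $v'=v+e_2$, the event $\{S\lr_{V\cup\{v,v'\}}Q_{v'}\}$ now has conditional probability at least $1-\delta$. Revealing cubes other than $R_{v'}$ later does not change this conditional probability, so the invariant is preserved.

The event $E_v$ implies $S\lr_{V\cup\{v,v'\}}Q_v$. By \eqref{eq:relay} at $p'$ and Markov's inequality, given the past, the probability that $v$ is not open is at most
\[
\delta+2\cdot\frac{5\ep}{\delta}=2\delta .
\]
The set of open sites therefore dominates the cluster of the origin in oriented site percolation of density $1-2\delta$, and it is infinite with positive probability. In that case $S$ is connected inside $\bbR^2\times[-n,n]^{d-2}$ to infinitely many of the balls $Q_v$. Only finitely many cells meet $S$, so the black part of the slab has an unbounded component. \qed

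\end{document}
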